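\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\E}{\mathcal E}

\begin{document}

\title[A sharp and effective partial $C^0$-estimate]{A lower Ricci bound implies a sharp and effective partial $C^0$-estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Bergman kernel $\rho_k$ of a polarized K\"ahler manifold, to leading order, from a lower bound on the Ricci curvature alone. At a point whose unit ball has volume $\kappa$, and for $k$ outside $O(\log\frac1\kappa)$ dyadic intervals, the ratio of $\rho_k$ to the heat kernel at time $\frac1{2k}$ is close to $1$ or to $0$, according to a divisibility condition on $k$. This gives Tian's partial $C^0$-estimate with computable constants, with the Euclidean leading coefficient, and at a level $k$ that is polynomial in $1/\kappa$. The proof uses neither Cheeger-Colding theory nor Ricci flow. Applications to singular limits and to the K\"ahler-Ricci flow are given.
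\end{abstract}

\maketitle

\section{Introduction}

Let $(M,L,\omega)$ be a compact polarized K\"ahler manifold of complex dimension $n$, so that $L$ is a Hermitian holomorphic line bundle with curvature $-\sqrt{-1}\omega$. With $dV=\omega^n/n!$, its Bergman kernels are
$$\rho_k(x)=\sup\Big\{|s(x)|^2:\ s\in H^0(M,L^k),\ \int_M|s|^2dV\le1\Big\}.$$
For a fixed metric, $\rho_k\sim(k/2\pi)^n$ as $k\to\infty$ \cite{T1,Ze}. Tian's conjecture on the partial $C^0$-estimate \cite{T2} asks for a lower bound that is uniform in the metric:

{\it If $M$ is Fano, $\omega\in2\pi c_1(M)$ and $\Ric(\omega)\ge t_0\omega$ with $t_0>0$, then $\rho_l\ge b$ on $M$ for some $l\in\mathbb N$ and $b>0$ depending only on $n$ and $t_0$.}

The estimate was proved by Tian for K\"ahler-Einstein surfaces \cite{T3}, and by Donaldson-Sun for non-collapsed polarized manifolds with bounded Ricci curvature \cite{DS}. Versions of it are the main step in the solution of the Yau-Tian-Donaldson conjecture \cite{CDS,T4,Sz}. Chen-Wang proved Tian's conjecture \cite{CW}, and Liu-Sz\'ekelyhidi treated all non-collapsed polarized manifolds with Ricci curvature bounded below \cite{LS}. From their theorem K. Zhang obtained the bound $\rho_k\ge bk^n$ for all multiples $k$ of some $l$, and the estimate along the K\"ahler-Ricci flow \cite{ZhK}. Wang-Zhu then used it to give a new proof of the Hamilton-Tian conjecture \cite{WZ}.

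All of these proofs argue by contradiction on a Gromov-Hausdorff limit and its tangent cones. The proof in \cite{LS} also needs Perelman's pseudo-locality theorem. This leaves three questions. First, can $l$ and $b$ be computed? Second, how do they degenerate when the volume collapses? Third, what is the true size of $\rho_k$? On the last point, Donaldson-Sun conjectured a uniform lower bound with a coefficient close to $(2\pi)^{-n}$ \cite[Section 5]{DS}, and S. Zhou disproved this by a computation on orbifolds \cite{Zho}.

The following theorem addresses all three. We denote by $p_t(x,y)$ the heat kernel of $M$, which is $(4\pi t)^{-n}e^{-|x-y|^2/4t}$ on $\mathbb C^n$.

\begin{theo}\label{main}
There is a computable constant $A=A(n)$ with the following property. Suppose that $\Ric(\omega)\ge-\omega$, and that a point $x\in M$ satisfies $\vol\,B(x,1)\ge\kappa$, where $0<\kappa\le\frac12$. Then there is a positive integer $N\le A/\kappa$ for which the following two statements hold.

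1) For every $\epsilon\in(0,\frac12)$ there is a set $E$ of at most $\epsilon^{-A}\log\frac1\kappa$ non-negative integers, and for each integer $i\ge0$ outside $E$ a divisor $N_i$ of $N$, such that for $2^i\le k<2^{i+1}$,
\begin{align}\label{asymptotics}
\Big|\frac{\rho_k(x)}{p_{1/2k}(x,x)}-1\Big|\le\epsilon\quad{\rm if}\ N_i\mid k,
\qquad\quad
\frac{\rho_k(x)}{p_{1/2k}(x,x)}\le\epsilon\quad{\rm if}\ N_i\nmid k.
\end{align}
Moreover $N_{i'}\mid N_i$ when $i'>i$.

2) For every multiple $k\ge\kappa^{-A}$ of $N$,
\begin{align}\label{all-k}
\rho_k(x)\ge\exp(-\kappa^{-A})\,k^n.
\end{align}
\end{theo}

Nothing is assumed about the diameter, or about the volume away from $x$. By Cheeger-Yau's comparison theorem \cite{CY},
\begin{align}\label{cheeger-yau}
p_{1/2k}(x,x)\ge\Big(1-\frac{C(n)}k\Big)\Big(\frac k{2\pi}\Big)^n.
\end{align}
So the lower bound predicted by Donaldson-Sun does hold at each point, for the multiples of $N$ outside a bounded number of dyadic intervals. The dichotomy (\ref{asymptotics}) is familiar at an orbifold point of a fixed metric \cite{DLM}, where $N_i$ is the order of the character by which the isotropy group acts on $L$.

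In the corollaries, $A$ again denotes a computable constant depending only on $n$.

\begin{cor}\label{partial}
Suppose that $\Ric(\omega)\ge-\omega$ and $0<\kappa\le\frac12$.

1) If $\vol\,B(x,1)\ge\kappa$, then $\rho_k(x)\ge\frac12(k/2\pi)^n$ for some $k\le\kappa^{-A}$.

2) If $\vol\,B(x,1)\ge\kappa$ for all $x$, there is an integer $l\le e^{A/\kappa}$, depending only on $n$ and $\kappa$, such that $\rho_k\ge\exp(-\kappa^{-A})k^n$ on $M$ for every positive multiple $k$ of $l$.

3) In the setting of Tian's conjecture, with $t_0\le1$, one can take $\kappa=t_0^n/A$.
\end{cor}

Flat tori show that the logarithm in Theorem \ref{main} and the power of $\kappa$ in Corollary \ref{partial}-1) cannot be avoided (Remark \ref{torus}). We do not determine the best exponent. For limits of K\"ahler-Einstein Fano manifolds, an explicit bound on the Cartier index is known from the algebraic work of Xu-Zhuang \cite{XZ}. To our knowledge, no computable lower bound for the Bergman kernel was known in the setting of Tian's conjecture.

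Since the number of exceptional intervals is uniform, (\ref{asymptotics}) passes to limit spaces. This gives the leading term of Tian's expansion at an arbitrary singular point.

\begin{cor}\label{limit}
Let $(M_\alpha,L_\alpha,\omega_\alpha,x_\alpha)$ satisfy the assumptions of Theorem \ref{main} with the same $\kappa$, and converge to $(X,x_\infty)$ in the pointed Gromov-Hausdorff topology. Pass to a subsequence along which $\rho_k(x_\alpha)\to\rho_k^\infty$ for every $k$. Let $\Theta\in(0,1]$ be the volume density of $X$ at $x_\infty$. Then there is an integer $N_\infty\le A/\kappa$ such that, as $k\to\infty$, $(2\pi/k)^n\rho_k^\infty$ tends to $1/\Theta$ along the multiples of $N_\infty$ and to $0$ along the other integers.
\end{cor}

We also obtain an effective form of the estimate along the K\"ahler-Ricci flow.

\begin{cor}\label{flow}
Let $M$ be Fano and $\omega\in2\pi c_1(M)$. Define $h$ and $\psi$, up to constants, by
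$$\Ric(\omega)-\omega=\ddbar h,\qquad\Ric(\omega+\ddbar\psi)=\omega,$$
and suppose that ${\rm osc}\,h+{\rm osc}\,\psi\le B$. Put $\kappa=e^{-nB}/A$, and let $l$ be as in Corollary \ref{partial}-2). Then $\rho_k(\omega)\ge\exp(-\kappa^{-A}-kB)k^n$ for every positive multiple $k$ of $l$.
\end{cor}

Along the normalized K\"ahler-Ricci flow, $B$ is bounded by Perelman's estimates and Moser iteration (see \cite{ZhK} and \cite[Section 2.2]{WZ}). Thus the partial $C^0$-estimate on which \cite{WZ} rests needs neither pseudo-locality nor the structure theory of limit spaces.

As in \cite{T1,DS}, our proof constructs a peak section at a scale where $M$ is almost conical. We detect these scales by the entropy of the heat kernel, as Cheeger-Jiang-Naber do in \cite{CJN}. The difficulty is the holonomy of $L$, which Donaldson-Sun handle on the regular part of a tangent cone. We measure it instead by a subadditive function $\Lambda(k)$, the least Lipschitz constant of a section of $L^k$ having unit length at $x$. There are two new steps. A heat kernel lower bound on the circle bundle of $L$ gives one integer $N\le A/\kappa$ with $\Lambda(N)$ bounded. Then a Bochner formula gives a gap for $\Lambda$ at every almost conical scale, with constants that do not depend on $\kappa$. The Ricci curvature of the circle bundle has been used before in geometric quantization, by Hattori-Yamashita \cite{HY}.

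Section 2 collects estimates for heat kernels. In Section 3 we study $\Lambda$ (cf. Proposition \ref{seed} and Proposition \ref{gap}). Theorem \ref{main} and its corollaries are proved in Section 4.

\section{Heat kernel estimates}

From now on, $(M,L,\omega)$, $x$ and $\kappa$ are as in Theorem \ref{main}. The letters $C,c$ denote positive constants that depend only on $n$ and may change from line to line. Each of them is obtained by elementary operations from the constants in the next subsection, so it is computable.

\subsection{Li-Yau's estimates}
Consider a closed Riemannian manifold of dimension $2n$ or $2n+1$ with $\Ric\ge-2g$. Write $V(y,t)=\vol\,B(y,\sqrt t)$ and $d=d(y,z)$. We use the Bishop-Gromov inequality and the following results of \cite{LY}. For all $t>0$,
\begin{align}\label{upper}
p_t(y,z)\le C\big(V(y,t)V(z,t)\big)^{-\frac12}\exp\Big(Ct-\frac{d^2}{5t}\Big).
\end{align}
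For $0<t\le1$,
\begin{align}\label{gauss}
\frac c{V(y,t)}e^{-Cd^2/t}\le p_t(y,z)\le\frac C{V(y,t)}e^{-d^2/6t}.
\end{align}
A positive solution $u$ of the heat equation satisfies, for $0<s\le t\le1$,
\begin{align}
&|\nabla\log u|^2-2\partial_t\log u\le C/t,\label{li-yau}\\
&u(y,s)\le(t/s)^Cu(y,t),\qquad u(y,t/2)\le Ce^{Cd^2/t}u(z,t).\label{harnack}
\end{align}
On $M$ we have $c\kappa t^n\le V(x,t)\le Ct^n$ for $t\le1$.

\subsection{Heat flow of sections}
Let $P_t=e^{t\Delta}$ be the heat semigroup on functions. Let $\nabla$ be the Chern connection of $L^k$, and let $S_t=e^{-t\nabla^*\nabla}$, with kernel $K_k(t,y,z)$. Kato's inequality and the maximum principle give
\begin{align}\label{kato}
|K_k(t,y,z)|\le p_t(y,z).
\end{align}
The next lemma is proved by the usual semigroup interpolation (cf. \cite{BGL}).

\begin{lem}\label{gradient}
Let $k\ge0$, $0<t\le1$ and $kt\le1$. Then every Lipschitz section $\sigma$ of $L^k$ satisfies
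$$c\,t|\nabla S_t\sigma|^2\le P_t|\sigma|^2-|S_t\sigma|^2\le C\,tP_t|\nabla\sigma|^2.$$
\end{lem}

\begin{proof}
Put $\sigma_s=S_s\sigma$. The curvature $-\sqrt{-1}k\omega$ is parallel and $\Ric\ge-g$. So the Bochner formula gives
$$(\partial_s-\Delta)|\sigma_s|^2=-2|\nabla\sigma_s|^2,\qquad(\partial_s-\Delta)|\nabla\sigma_s|^2\le C(1+k)|\nabla\sigma_s|^2.$$
Let $G(s)=P_{t-s}|\nabla\sigma_s|^2$. The first formula shows that $P_t|\sigma|^2-|\sigma_t|^2=2\int_0^tG(s)ds$. The second shows that $cG(t)\le G(s)\le CG(0)$.
\end{proof}

\subsection{Almost conical scales}
Define $f_t$ and the probability measure $\nu_t$ by
$$p_t(x,\cdot)=(4\pi t)^{-n}e^{-f_t},\qquad d\nu_t=p_t(x,\cdot)\,dV.$$
Integrating (\ref{li-yau}) and (\ref{gauss}), we get for $t\le1$,
\begin{align}\label{moments}
\int_M\Big(t|\nabla f_t|^2+\frac{d(x,\cdot)^2}t\Big)d\nu_t\le C.
\end{align}
Lemma \ref{gradient} with $k=0$, evaluated at $x$, is the Poincar\'e inequality
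\begin{align}\label{poincare}
\int_M\Big(u-\int_Mu\,d\nu_t\Big)^2d\nu_t\le Ct\int_M|\nabla u|^2d\nu_t.
\end{align}
We set
$$\E(t)=t^2\int_M\Big|\nabla^2f_t-\frac g{2t}\Big|^2d\nu_t.$$

\begin{lem}\label{entropy}
We have $\displaystyle\int_0^1\E(t)\frac{dt}t\le C\log\frac1\kappa$.
\end{lem}

\begin{proof}
Let $\mathcal W(t)=\int_M(t|\nabla f_t|^2+f_t-2n)\,d\nu_t$. By Ni's entropy formula \cite{Ni} and (\ref{moments}),
$$\mathcal W'(t)=-2t\int_M\Big(\Big|\nabla^2f_t-\frac g{2t}\Big|^2+\Ric(\nabla f_t,\nabla f_t)\Big)d\nu_t\le-\frac{2\E(t)}t+C.$$
By (\ref{gauss}), $\log\kappa-C\le f_t\le C+Cd(x,\cdot)^2/t$. Hence $\log\kappa-C\le\mathcal W(t)\le C$ on $(0,1]$, and the lemma follows by integration.
\end{proof}

\section{Holonomy of the polarization}

\begin{defi}
For $k\in\mathbb Z$, let $\Lambda(k)$ be the infimum of $\sup_M|\nabla\sigma|$ over all Lipschitz sections $\sigma$ of $L^k$ with $|\sigma|\le1$ and $|\sigma(x)|=1$.
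\end{defi}

The infimum is attained. The condition $|\sigma|\le1$ may be dropped, since replacing $\sigma$ by $\sigma/\max\{1,|\sigma|\}$ does not increase $|\nabla\sigma|$. Complex conjugation and tensor products give
\begin{align}\label{subadditive}
\Lambda(0)=0,\qquad\Lambda(-k)=\Lambda(k),\qquad\Lambda(k+k')\le\Lambda(k)+\Lambda(k').
\end{align}
The number $\Lambda(1)$ need not be bounded in terms of $\kappa$, because $x$ may approach an orbifold point. We first find a power of $L$ for which there is a bound.

\subsection{The circle bundle}

\begin{prop}\label{seed}
There is a positive integer $N\le C/\kappa$ with $\Lambda(N)\le C\kappa^{-2}$.
\end{prop}

\begin{proof}
Let $\pi:Y\to M$ be the unit circle bundle of $L$, with connection form $\theta$ and metric $\pi^*g+\theta^2$. Since $d\theta=\pm\pi^*\omega$ and $\omega$ is parallel, the Ricci tensor of $Y$ equals $\Ric-\frac12g$ on horizontal vectors and $\frac n2$ on the unit vertical vector, and it has no mixed terms. So the estimates of Subsection 2.1 apply to $Y$.

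Fix $y\in\pi^{-1}(x)$, and let $q(t)$ be the heat kernel of $Y$ at $(y,y)$. For $t\le1$, (\ref{gauss}) and (\ref{harnack}) give
\begin{align}\label{q}
q(t)\ge c\,t^{-n-\frac12},\qquad q(t/2)\le Cq(t).
\end{align}
Put $K_k(t)=K_k(t,x,x)$. This is a positive non-increasing function of $t$, and $K_{-k}=K_k$. Fourier decomposition along the fibres gives
$$2\pi q(t)=\sum_{k\in\mathbb Z}e^{-k^2t}K_k(t).$$
For $R>0$ we have
$$\sum_{|k|>R/\sqrt t}e^{-k^2t}K_k(t)\le e^{-R^2/2}\sum_{k\in\mathbb Z}e^{-k^2t/2}K_k(t/2)=2\pi e^{-R^2/2}q(t/2).$$
By (\ref{q}) we can fix $R=R(n)\ge1$ so that the right side is at most $\pi q(t)$. Thus
$$\sum_{|k|\le R/\sqrt t}K_k(t)\ge c_1t^{-n-\frac12},\qquad{\rm while}\qquad K_0(t)=p_t(x,x)\le C_1\kappa^{-1}t^{-n}.$$
Take $\sqrt t=\kappa\min\{1/R,\,c_1/2C_1\}$. Then the term $k=0$ is at most half of the lower bound. So there is an integer $N$ with $1\le N\le R/\sqrt t$ and $K_N(t)\ge ct^{-n}$. Note that $Nt\le1$.

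Let $e\in L^N_x$ be a unit vector, and put
$$\sigma=\frac{K_N(t,\cdot,x)e}{K_N(t)}=S_{t/2}\Big(\frac{K_N(t/2,\cdot,x)e}{K_N(t)}\Big).$$
Then $|\sigma(x)|=1$. By (\ref{kato}) and (\ref{gauss}), the section in parentheses is bounded by $C/\kappa$. Lemma \ref{gradient} now gives $|\nabla\sigma|\le C\kappa^{-1}t^{-1/2}\le C\kappa^{-2}$.
\end{proof}

\subsection{A gap at almost conical scales}
Fix $t\in(0,\frac14]$ and write $f=f_t$, $\nu=\nu_t$. On $L^k$ we consider the unitary connection
\begin{align}\label{connection}
D=\nabla+kt(\partial f-\dbar f).
\end{align}
These connections are compatible with tensor products. The curvature $F$ of $D$ satisfies $\sqrt{-1}F=k(\omega-2t\ddbar f)$, and hence
\begin{align}\label{curvature}
t^2\int_M|F|^2d\nu\le C(kt)^2\E(t).
\end{align}

\begin{defi}
A Lipschitz section $\zeta$ of $L^k$ is $\delta$-parallel at time $t$ if $|\zeta|\le1$ and
$$\nu(\{|\zeta|<1\})+t\int_M|D\zeta|^2d\nu\le\delta.$$
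\end{defi}

A product of $m$ sections that are $\delta$-parallel at time $t$ is $m^2\delta$-parallel at time $t$.

\begin{lem}\label{parallel}
There are constants $a,\delta_1\in(0,\frac14]$, depending only on $n$, with the following property. If $0<\delta\le\delta_1$, $\E(t)\le\delta$, $0\le kt\le a$ and $\Lambda(k)\le at^{-1/2}$, then $L^k$ has a $C\delta$-parallel section at time $t$.
\end{lem}

\begin{proof}
In this proof we use the metric $g/t$, which we still denote by $g$, and all $L^p$-norms are taken with respect to $\nu$. Then $\Ric\ge-\frac14g$, and by (\ref{curvature}),
$$\|\nabla^2f-\tfrac12g\|_2^2+\|F\|_2^2\le C\delta.$$
Let $\sigma$ realize $\Lambda(k)$, so that $|\nabla\sigma|\le a$ and $|\sigma|\ge1-a\,d(x,\cdot)$. By (\ref{moments}),
\begin{align}\label{initial}
\|D\sigma\|_2^2\le Ca^2,\qquad\|\sigma\|_2^2\ge1-Ca.
\end{align}

Let $D^*$ be the adjoint of $D$ with respect to $\nu$, and put $\sigma_s=e^{-sD^*D}\sigma$. By the maximum principle, $|\sigma_s|\le1$. For $s>0$ set
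$$I=\|D\sigma_s\|_2^2,\qquad X=\|D^*D\sigma_s\|_2,\qquad Z=\|D^2\sigma_s\|_2.$$
The weighted Weitzenb\"ock formula for an $L^k$-valued $1$-form $\alpha$ reads
$$\|d^D\alpha\|_2^2+\|D^*\alpha\|_2^2=\|D\alpha\|_2^2+\int_M\Big((\Ric+\nabla^2f)(\alpha,\alpha)+\langle F*\alpha,\alpha\rangle\Big)d\nu,$$
where $|F*\alpha|\le C|F||\alpha|$. We take $\alpha=D\sigma_s$, for which $d^D\alpha=F\sigma_s$. This gives
\begin{align}\label{bochner}
X^2\ge Z^2+\tfrac14I-C\sqrt\delta\,\|D\sigma_s\|_4^2-C\delta.
\end{align}
Since $|\sigma_s|\le1$, an integration by parts shows that
$$\int_M|D\sigma_s|^4d\nu\le\int_M|D\sigma_s|^2\big(|D^*D\sigma_s|+2|D^2\sigma_s|\big)d\nu.$$
Hence $\|D\sigma_s\|_4^2\le X+2Z$, and therefore $C\sqrt\delta\,\|D\sigma_s\|_4^2\le X^2+Z^2+C'\delta$. Inserting this in (\ref{bochner}), we obtain
$$\frac{dI}{ds}=-2X^2\le-\frac14I+C\delta.$$
With (\ref{initial}), this yields $I(s)\le Ca^2e^{-s/4}+C\delta$.

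Let $T=4\log\frac1\delta$. Then $I(T)\le C\delta$. Since $\frac d{ds}\|\sigma_s\|_2^2=-2I$, we also have
$$\|\sigma_T\|_2^2\ge1-Ca-C\delta\log\tfrac1\delta\ge\tfrac34,$$
provided that $a$ and $\delta_1$ are small. The function $u=|\sigma_T|$ satisfies $|\nabla u|\le|D\sigma_T|$ and $\int u\,d\nu\ge\int u^2d\nu\ge\frac34$. So (\ref{poincare}) and Chebyshev's inequality give $\nu(\{u<\frac12\})\le C\delta$. The section $\zeta=\sigma_T/\max\{u,\frac12\}$ has $|D\zeta|\le2|D\sigma_T|$, and it is $C\delta$-parallel.
\end{proof}

The constant $a$ is now fixed.

\begin{prop}\label{gap}
There are constants $\gamma\in(0,a]$ and $\delta_0\in(0,\delta_1]$, depending only on $n$, such that if $t\le\frac14$, $\E(t)\le\delta_0$ and $0\le kt\le\gamma$, then
$$\Lambda(k)\le a\,t^{-1/2}\quad\Longrightarrow\quad\Lambda(k)\le\frac a8\,t^{-1/2}.$$
\end{prop}

\begin{proof}
Let $\zeta$ be given by Lemma \ref{parallel} with $\delta=\delta_0$, and put $\beta=\delta_0+\gamma^2$. By (\ref{connection}) and (\ref{moments}),
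$$P_t\big(1-|\zeta|^2+t|\nabla\zeta|^2\big)(x)\le C\beta.$$
Consider $\xi=S_{t/2}\zeta$, which satisfies $|\xi|\le1$. Lemma \ref{gradient} and (\ref{harnack}) give
$$1-|\xi(x)|^2\le C\beta,\qquad t|\nabla\xi|^2\le CtP_{t/2}|\nabla\zeta|^2\le Ce^{CR^2}\beta\quad{\rm on}\ B(x,R\sqrt t).$$
If $\beta$ is small, then $|\xi(x)|\ge\frac12$. Multiplying $\xi/|\xi(x)|$ by $(1-d(x,\cdot)/R\sqrt t)_+$, we get
$$\Lambda(k)\le2\Big(\frac1R+Ce^{CR^2}\sqrt\beta\Big)t^{-1/2}.$$
It remains to take $R=32/a$, and then $\gamma$ and $\delta_0$ small.
\end{proof}

\subsection{Iteration over scales}
We say that $k$ is {\it $j$-flat} if $\Lambda(k)\le a2^{j/2}$. A $j$-flat integer is also $(j+1)$-flat. We say that $j\ge2$ is {\it conical} if $\E(t)\le\delta_0$ for some $t\in[2^{-j-1},2^{-j}]$. By Lemma \ref{entropy}, at most $C\log\frac1\kappa$ integers are not conical. Proposition \ref{gap} shows that
\begin{align}\label{dyadic-gap}
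\Lambda(k)\le\frac a4\,2^{j/2}\qquad\mbox{if $j$ is conical, $0\le k\le\gamma2^j$, and $k$ is $j$-flat.}
\end{align}
Let $N$ be the integer in Proposition \ref{seed}.

\begin{prop}\label{scales}
There is a set $E_0\supset\{0,1\}$ of at most $C\log\frac1\kappa$ non-negative integers such that the following holds for every integer $j\ge0$ outside $E_0$.

1) There is a positive multiple $Q_j$ of $N$ with $\gamma2^{j-2}\le Q_j\le\gamma2^j$, such that all multiples of $N$ in $[0,Q_j]$ are $j$-flat.

2) There is a divisor $m_j$ of $N$ such that an integer $r\in[0,N)$ is $j$-flat if and only if $m_j\mid r$.

3) If $j'>j$ and $j'\notin E_0$, then $m_{j'}\mid m_j$. If $j+1\notin E_0$, then $m_{j+1}=m_j$.
\end{prop}

\begin{proof}
By Proposition \ref{seed}, there is $j_0$ with $2\le j_0\le C\log\frac1\kappa$ such that $N$ is $j_0$-flat and $N\le\gamma2^{j_0}$. For $j\ge j_0$, let $Q_j$ be the largest multiple of $N$ in $[0,\gamma2^j]$ such that all multiples of $N$ in $[0,Q_j]$ are $j$-flat. Then $N\le Q_j\le Q_{j+1}$.

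Suppose that $j$ is conical. Each multiple of $N$ in $[0,4Q_j]$ is a sum of four multiples of $N$ in $[0,Q_j]$. So it is $j$-flat, by (\ref{subadditive}) and (\ref{dyadic-gap}). The largest multiple of $N$ in $[0,\gamma2^{j+1}]$ is at least $\gamma2^j$. Therefore
$$Q_{j+1}\ge\min\{4Q_j,\ \gamma2^j\}.$$
Put $y_j=\max\{0,\log_2(\gamma2^{j-1}/Q_j)\}$. We have shown that
$$y_{j+1}\le\max\{y_j-1,0\}\quad\mbox{if $j$ is conical,}\qquad y_{j+1}\le y_j+1\quad\mbox{in all cases.}$$
Hence the number of conical $j\ge j_0$ with $y_j\ge1$ is at most $y_{j_0}$ plus the number of non-conical integers. Since $y_{j_0}\le j_0$, this is at most $C\log\frac1\kappa$. Let $E_0$ consist of all $j$ that are less than $j_0$, or are not conical, or have $y_j\ge1$. Then 1) holds.

For $j\notin E_0$, let $G_j\subset\mathbb Z/N$ be the set of classes whose representative in $[0,N)$ is $j$-flat. If $r,r'$ are two such representatives, then (\ref{dyadic-gap}) applies to $r$, $r'$ and $N$. By (\ref{subadditive}), both $r+r'$ and $r+r'-N$ are $j$-flat. Thus $G_j$ is a subgroup, which proves 2). The groups $G_j$ increase with $j$. If $j+1$ is conical, then (\ref{dyadic-gap}) shows that every $(j+1)$-flat $r\in[0,N)$ is $j$-flat. This proves 3).
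\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}

\subsection{Holomorphic sections}
In this section $\|\cdot\|$ is the $L^2$-norm with respect to $dV$, and $\Pi$ is the orthogonal projection onto $H^0(M,L^k)$. On sections of $L^k$,
$$H:=2\dbar^*\dbar=\nabla^*\nabla-nk.$$
By the Bochner-Kodaira inequality, the non-zero eigenvalues of $H$ are at least $2(k-1)$. So for $k\ge2$ we have H\"ormander's estimate
\begin{align}\label{hormander}
\|s-\Pi s\|^2\le\frac2k\|\dbar s\|^2.
\end{align}
A holomorphic section satisfies $s=e^nS_{1/k}s$. Hence Lemma \ref{gradient} and (\ref{gauss}) give, for $k\ge1$,
\begin{align}\label{c1}
|s|^2+\frac1k|\nabla s|^2\le\frac{C\|s\|^2}{V(x,1/k)}\qquad{\rm on}\ B(x,k^{-1/2}).
\end{align}

We now compare the Bergman kernel with the heat kernel at an almost conical scale.

\begin{prop}\label{peak}
Let $k\ge2$ and $0<\delta\le\frac14$. Suppose that $1-\sqrt\delta\le2kt\le1$ and $\E(t)\le\delta$. Then

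1) $\rho_k(x)\le(1+C\delta^c)\,p_{1/2k}(x,x)$;

2) $\rho_k(x)\ge(1-C\delta^c)\,p_{1/2k}(x,x)$, if $L^k$ has a $\delta$-parallel section at time $t$.
\end{prop}

\begin{proof}
The function $t\mapsto p_t(x,x)$ is non-increasing. So by (\ref{harnack}), it suffices to prove both statements with $p_t(x,x)$ in place of $p_{1/2k}(x,x)$. Write $p=p_t(x,\cdot)$, $f=f_t$ and $V=V(x,t)$. By (\ref{gauss}), and by Lemma \ref{gradient} applied to $p=P_{t/2}\,p_{t/2}(x,\cdot)$,
\begin{align}\label{p-bounds}
p\le C/V\ \ {\rm on}\ M,\qquad p\ge c/V\ \ {\rm and}\ \ |\nabla p|\le Ct^{-1/2}/V\ \ {\rm on}\ B(x,\sqrt t).
\end{align}

1). Let $s$ be holomorphic with $\|s\|=1$. Then $\Delta\log|s|^2\ge-2nk$ in the sense of distributions. Together with Jensen's inequality, this gives
$$\log|s(x)|^2\le\int_M\log|s|^2d\nu_t+2nkt\le\int_M\log p\,d\nu_t+n.$$
In other words,
\begin{align}\label{jensen}
\log\frac{\rho_k(x)}{p(x)}\le f(x)-\int_Mf\,d\nu_t+n.
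\end{align}
Let $0<\eta<1$. By (\ref{p-bounds}), $f\ge f(x)-Ct^{-1/2}d(x,\cdot)$ on $M$. So (\ref{moments}) gives
$$\int_Mf\,d\nu_{\eta t}\ge f(x)-C\sqrt\eta.$$
For $\eta t\le\tau\le t$ we have $\nu_\tau\le\eta^{-C}\nu_t$, by (\ref{harnack}). Also $\int|\Delta f-n/t|\,d\nu_t\le C\sqrt\delta/t$. Therefore
$$\int_Mf\,d\nu_t-\int_Mf\,d\nu_{\eta t}=\int_{\eta t}^t\int_M\Delta f\,d\nu_\tau\,d\tau\ge n(1-\eta)-C\eta^{-C}\sqrt\delta.$$
Thus the right side of (\ref{jensen}) is at most $C\sqrt\eta+C\eta^{-C}\sqrt\delta$. Taking for $\eta$ a small power of $\delta$, we get 1).

2). Let $\zeta$ be $\delta$-parallel, and put $s_0=\sqrt p\,\zeta$. Then $\|s_0\|\le1$, and by (\ref{connection}),
$$\dbar s_0=\sqrt p\,\Big(D^{0,1}\zeta+\big(kt-\tfrac12\big)\dbar f\otimes\zeta\Big).$$
So $\|\dbar s_0\|^2\le Ck\delta$, by (\ref{moments}). In view of (\ref{hormander}), the holomorphic section $s=\Pi s_0$ satisfies $\|s\|\le1$ and $\|s-s_0\|^2\le C\delta$. Since $|\zeta|=1$ outside a set of $\nu_t$-measure at most $\delta$, the function $w=\big||s|-\sqrt p\big|$ satisfies
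$$\int_Mw^2dV\le C\delta.$$
By (\ref{c1}) and (\ref{p-bounds}), $w\le CV^{-1/2}$ and $|\nabla w|\le C(tV)^{-1/2}$ on $B(x,\sqrt t)$. Write $w(x)=\mu V^{-1/2}$. Then $w\ge\frac12w(x)$ on $B(x,c\mu\sqrt t)$, and this ball has volume at least $c\mu^{2n}V$. Hence $\mu^{2n+2}\le C\delta$. Since $p(x)\ge c/V$, we conclude that
$$\rho_k(x)\ge|s(x)|^2\ge\big(1-C\delta^{\frac1{2n+2}}\big)p(x).\qedhere$$
\end{proof}

For (\ref{all-k}) we need a global bound on peak sections. It follows from an off-diagonal decay estimate of a well-known type (cf. \cite{MM}). We give the proof, to show that only the volume at $x$ enters.

\begin{lem}\label{off-diagonal}
If $k\ge C$, the kernel of $\Pi$ satisfies $|\Pi(y,x)|\le C/V(x,1/k)$ for all $y\in M$.
\end{lem}

\begin{proof}
Put $t=1/k$, $\varrho=d(x,y)/\sqrt t$ and $U=(V(x,t)V(y,t))^{-1/2}$. Let $T\ge t$. We expand in eigensections of $H$, and use the spectral gap, the Cauchy-Schwarz inequality and (\ref{kato}). This gives
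$$|(e^{-TH}-\Pi)(y,x)|\le e^{-k(T-t)}\big(e^{-tH}(x,x)\,e^{-tH}(y,y)\big)^{1/2}\le CUe^{-kT}.$$
By (\ref{kato}) and (\ref{upper}),
$$|e^{-TH}(y,x)|\le CU\exp\Big(CkT-\frac{\varrho^2}{5kT}\Big).$$
Take $kT=1+c\varrho$ with $c$ small. Then $|\Pi(y,x)|\le CUe^{-c\varrho}$. By the Bishop-Gromov inequality, $V(x,t)\le C(1+\varrho)^{2n}e^{C\varrho\sqrt t}V(y,t)$. The lemma follows once $t$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We keep $N$, $E_0$, $Q_j$ and $m_j$ from Proposition \ref{scales}.

\begin{proof}[Proof of 1)]
Let $\delta=\epsilon^{C_2}\le\delta_1$ and $J=\lceil C_2\log\frac1\epsilon\rceil$, where $C_2=C_2(n)$ is large. Define $E$ by requiring that $i\notin E$ if and only if the following two conditions hold:

(i) none of $i+1,\dots,i+1+J$ lies in $E_0$;

(ii) for every $k\in[2^i,2^{i+1})$ there is a time $t$ with $1-\sqrt\delta\le2kt\le1$ and $\E(t)\le\delta$.

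If (ii) fails, the integral of $\E(t)\,dt/t$ over $[2^{-i-3},2^{-i-1}]$ is at least $\delta^{3/2}$. So Lemma \ref{entropy} and Proposition \ref{scales} give
$$\#E\le C\big(J+1+\delta^{-3/2}\big)\log\tfrac1\kappa\le\epsilon^{-A}\log\tfrac1\kappa.$$
For $i\notin E$ we put $j=i+1$ and $N_i=m_j$. The divisibility $N_{i'}\mid N_i$ follows from Proposition \ref{scales}-3).

Let $2^i\le k<2^{i+1}$, and let $t$ be as in (ii). Then $t\le2^{-j}\le\frac14$. Write $k=r+k'$, where $0\le r<N$ and $N\mid k'$. Since $k'<2^j$ and $Q_j\ge\gamma2^{j-2}$,
\begin{align}\label{decomposition}
\mbox{$k'$ is a sum of at most $C$ integers in $[0,\gamma2^j]$, each of which is $j$-flat.}
\end{align}

Suppose first that $N_i\mid k$. Then $r$ is also $j$-flat, and $r\le\gamma2^j$. So Lemma \ref{parallel} applies at time $t$ to $r$ and to each summand in (\ref{decomposition}). The product of the resulting sections is a $C\delta$-parallel section of $L^k$. Proposition \ref{peak}, with $C\delta$ in place of $\delta$, now gives the first estimate in (\ref{asymptotics}), provided that $C_2$ is large.

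For the second estimate, suppose that $\rho_k(x)>\epsilon\,p_{1/2k}(x,x)$. We show that $N_i\mid k$. By (\ref{gauss}), there is a holomorphic section $s$ with $|s(x)|=1$ and $\|s\|^2\le CV(x,1/k)/\epsilon$. By (\ref{c1}), $|s|^2+|\nabla s|^2/k\le C/\epsilon$ on $B(x,k^{-1/2})$. Multiplying $s$ by $(1-\sqrt k\,d(x,\cdot))_+$, we get $\Lambda(k)\le C\sqrt{k/\epsilon}$. Then (\ref{subadditive}) and (\ref{decomposition}) give
$$\Lambda(r)\le\Lambda(k)+\Lambda(k')\le C\epsilon^{-1/2}2^{j/2}\le a\,2^{(j+J)/2},$$
again provided that $C_2$ is large. So $r$ is $(j+J)$-flat, which means that $m_{j+J}\mid r$. By (i) and Proposition \ref{scales}-3), $m_{j+J}=m_j=N_i$. Hence $N_i\mid k$.
\end{proof}

\begin{proof}[Proof of 2)]
As in \cite{ZhK}, we multiply peak sections. Let $E$ be the set in 1) for $\epsilon=\frac14$, so that $\#E\le C\log\frac1\kappa$. Let $k\ge\kappa^{-A}$ be a multiple of $N$. If $A$ is large, one of the $\#E+1$ largest powers of $2$ not exceeding $k/4$ is a number $K=2^i$ with
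$$i\notin E,\qquad K\ge\kappa^Ck,\qquad K\ge4N,$$
and Lemma \ref{off-diagonal} applies at all levels $\ge K$.

The least multiple of $N$ in $[K,2K)$ is at most $5K/4$, and the greatest is at least $7K/4$. So every multiple of $N$ that is at least $4K$ is a sum of multiples of $N$ in $[K,2K)$. Write $k=k_1+\dots+k_m$ in this way. Then $m\le k/K\le\kappa^{-C}$.

By 1) and (\ref{gauss}), $\rho_{k_\alpha}(x)\ge c/V(x,1/k_\alpha)\ge cK^n$. Let $e_\alpha\in L_x^{k_\alpha}$ be a unit vector, and put $s_\alpha=\Pi(\cdot,x)e_\alpha/\rho_{k_\alpha}(x)\in H^0(M,L^{k_\alpha})$. Then
$$|s_\alpha(x)|=1,\qquad\|s_\alpha\|^2=\frac1{\rho_{k_\alpha}(x)}\le CK^{-n},\qquad\sup_M|s_\alpha|\le C,$$
where the last bound is Lemma \ref{off-diagonal}. The section $s_1\cdots s_m$ of $L^k$ has unit length at $x$, and its squared $L^2$-norm is at most $C^mK^{-n}$. Therefore
$$\rho_k(x)\ge C^{-m}(K/k)^nk^n\ge\exp(-\kappa^{-A})k^n.\qedhere$$
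\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{partial}]
1). Take $\epsilon=\frac14$ in Theorem \ref{main}. Let $i$ be the least integer outside $E$ with $2^i\ge\max\{N,3C(n)\}$, where $C(n)$ is the constant in (\ref{cheeger-yau}). Then $2^{i+1}\le\kappa^{-C}$, and $[2^i,2^{i+1})$ contains a multiple $k$ of $N$. For this $k$, (\ref{asymptotics}) and (\ref{cheeger-yau}) give $\rho_k(x)\ge\frac34\cdot\frac23(k/2\pi)^n$.

2). Let $A_0$ be the constant in Theorem \ref{main}. Let $l$ be the product of $\lceil\kappa^{-A_0}\rceil$ and the least common multiple of all positive integers up to $A_0/\kappa$. By Chebyshev's bound for the least common multiple, $l\le e^{A/\kappa}$. Now (\ref{all-k}) applies at every point.

3). The volume of $M$ is $(2\pi)^nc_1(M)^n/n!\ge(2\pi)^n/n!$, and its diameter is at most $Ct_0^{-1/2}$ by Myers' theorem. So the Bishop-Gromov inequality gives $\vol\,B(x,1)\ge ct_0^n$.
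\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
A convergent subsequence exists, because $\rho_k(x_\alpha)\le C\kappa^{-1}k^n$ by (\ref{c1}). Fix $\epsilon<\frac12$. After passing to a further subsequence, $N$ is independent of $\alpha$, and for each $i$ both the condition $i\in E$ and the integer $N_i$ are independent of $\alpha$ for large $\alpha$. The limit of the sets $E$ is finite. The limiting integers $N_i$ form a decreasing chain of divisors of $N$, so they equal some $N_\infty$ for large $i$.

The heat kernels converge to the heat kernel $p^X_t$ of $X$, and $(4\pi t)^np_t^X(x_\infty,x_\infty)\to1/\Theta$ as $t\to0$, since the tangent cones are metric cones \cite{Di}. So for all large $k$, (\ref{asymptotics}) holds for $\rho_k^\infty/p^X_{1/2k}(x_\infty,x_\infty)$, with $N_\infty$ in place of $N_i$. As $\epsilon<\frac12$, this property determines $N_\infty$, which is therefore independent of $\epsilon$. Now let $\epsilon\to0$.
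\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
Following \cite{ZhK}, we pass to the metric $\eta=\omega+\ddbar\psi$. It satisfies $\Ric(\eta)>0$ and $\Ric(\eta)-\eta=-\ddbar\psi$. By Futaki's inequality \cite[Section 2.4]{Fu}, the measure $e^{-\psi}\eta^n$ satisfies the Poincar\'e inequality with constant $1$. Thus the first non-zero eigenvalue of $\eta$ is at least $e^{-B}$. By Cheng's theorem \cite{Ch}, it is at most $C/{\rm diam}(M,\eta)^2$. So ${\rm diam}(M,\eta)\le Ce^{B/2}$, and every unit ball of $\eta$ has volume at least $ce^{-nB}$. Hence Corollary \ref{partial}-2) applies to $\eta$.

Normalize $h$ by $\eta^n=e^h\omega^n$. The Hermitian metrics on $K_M^{-1}$ with curvature forms $\eta$ and $\omega$ differ by the factor $e^{-\psi}$. Therefore
$$\rho_k(\omega)\ge e^{-k\,{\rm osc}\,\psi-{\rm osc}\,h}\rho_k(\eta)\ge e^{-kB}\rho_k(\eta).\qedhere$$
\end{proof}

\begin{rem}\label{torus}\rm
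Let $M=\mathbb C/(\ell\mathbb Z+2\pi\ell^{-1}\sqrt{-1}\,\mathbb Z)$ be a flat torus with $\ell$ small, and let $L$ have degree one. We may take $\kappa=\ell$. For a suitable choice of origin, the basis of theta functions gives, at $z=u+\sqrt{-1}v$,
$$\rho_k(z)=\frac1\ell\Big(\frac k\pi\Big)^{\frac12}\sum_{r\ {\rm mod}\ k}\ \Big|\sum_{j\equiv r}e^{2\pi\sqrt{-1}ju/\ell}\,e^{-\frac k2(v-\frac{2\pi j}{k\ell})^2}\Big|^2.$$
When $k\ell^2$ is small, $p_{1/2k}(z,z)$ is close to $\ell^{-1}(k/2\pi)^{1/2}$. So at $v=0$, the ratio in (\ref{asymptotics}) is close to $\sqrt2$ for all $k\le c\ell^{-2}$. Thus for $\epsilon=\frac14$ the set $E$ has at least $c\log\frac1\kappa$ elements.

At $v=\ell^{-\mu}$, with $0<\mu<1$ fixed and $\ell$ small, we have $\rho_k(z)\le\exp(-c\ell^{-2\mu})$ for all $k\le\ell^{\mu-1}$. So the exponent in Corollary \ref{partial}-1) cannot be less than $1$. Products with a fixed polarized torus give the same conclusions in every dimension.
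\end{rem}

\begin{thebibliography}{99}

\bibitem{BGL} Bakry, D., Gentil, I. and Ledoux, M., Analysis and geometry of Markov diffusion operators, Springer, 2014.

\bibitem{CJN} Cheeger, J., Jiang, W. and Naber, A., Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).

\bibitem{CY} Cheeger, J. and Yau, S.-T., A lower bound for the heat kernel, Comm. Pure Appl. Math. 34 (1981).

\bibitem{CDS} Chen, X., Donaldson, S. and Sun, S., K\"ahler-Einstein metrics on Fano manifolds, I--III, J. Amer. Math. Soc. 28 (2015).

\bibitem{CW} Chen, X. and Wang, B., Space of Ricci flows (II), Part B: weak compactness of the flows, J. Differential Geom. 116 (2020).

\bibitem{Ch} Cheng, S.-Y., Eigenvalue comparison theorems and its geometric applications, Math. Z. 143 (1975).

\bibitem{DLM} Dai, X., Liu, K. and Ma, X., On the asymptotic expansion of Bergman kernel, J. Differential Geom. 72 (2006).

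\bibitem{Di} Ding, Y., Heat kernels and Green's functions on limit spaces, Comm. Anal. Geom. 10 (2002).

\bibitem{DS} Donaldson, S. and Sun, S., Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, Acta Math. 213 (2014).

\bibitem{Fu} Futaki, A., K\"ahler-Einstein metrics and integral invariants, Lecture Notes in Math. 1314, Springer, 1988.

\bibitem{HY} Hattori, K. and Yamashita, M., Spectral convergence in geometric quantization --- the case of non-singular Lagrangian fibrations, preprint (2019).

\bibitem{LY} Li, P. and Yau, S.-T., On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986).

\bibitem{LS} Liu, G. and Sz\'ekelyhidi, G., Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, Geom. Funct. Anal. 32 (2022).

\bibitem{MM} Ma, X. and Marinescu, G., Exponential estimate for the asymptotics of Bergman kernels, Math. Ann. 362 (2015).

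\bibitem{Ni} Ni, L., The entropy formula for linear heat equation, J. Geom. Anal. 14 (2004).

\bibitem{Sz} Sz\'ekelyhidi, G., The partial $C^0$-estimate along the continuity method, J. Amer. Math. Soc. 29 (2016).

\bibitem{T1} Tian, G., On a set of polarized K\"ahler metrics on algebraic manifolds, J. Differential Geom. 32 (1990).

\bibitem{T2} Tian, G., K\"ahler-Einstein metrics on algebraic manifolds, Proceedings of the International Congress of Mathematicians, Kyoto, 1990.

\bibitem{T3} Tian, G., On Calabi's conjecture for complex surfaces with positive first Chern class, Invent. Math. 101 (1990).

\bibitem{T4} Tian, G., K-stability and K\"ahler-Einstein metrics, Comm. Pure Appl. Math. 68 (2015).

\bibitem{WZ} Wang, F. and Zhu, X., Tian's partial $C^0$-estimate implies Hamilton-Tian's conjecture, Adv. Math. 381 (2021).

\bibitem{XZ} Xu, C. and Zhuang, Z., Uniqueness of the minimizer of the normalized volume function, Camb. J. Math. 9 (2021).

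\bibitem{Ze} Zelditch, S., Szeg\H{o} kernels and a theorem of Tian, Int. Math. Res. Not. (1998).

\bibitem{ZhK} Zhang, K., Some refinements of the partial $C^0$ estimate, Anal. PDE 14 (2021).

\bibitem{Zho} Zhou, S., The asymptotic behaviour of Bergman kernels, preprint (2022).

\end{thebibliography}

\end{document}
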